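\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}\newcommand{\s}{\mathfrak s}\newcommand{\f}{\mathfrak f}
\newcommand{\z}{\mathfrak z}\renewcommand{\a}{\mathfrak a}\renewcommand{\b}{\mathfrak b}
\renewcommand{\c}{\mathfrak c}\renewcommand{\d}{\mathfrak d}\renewcommand{\k}{\mathfrak k}
\renewcommand{\l}{\mathfrak l}\renewcommand{\r}{\mathfrak r}\renewcommand{\t}{\mathfrak t}
\renewcommand{\u}{\mathfrak u}\newcommand{\so}{\mathfrak{so}}\newcommand{\su}{\mathfrak{su}}
\newcommand{\syp}{\mathfrak{sp}}\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}\newcommand{\Herm}{\mathrm{Herm}_0}\newcommand{\ImH}{\operatorname{Im}\mathbb H}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
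\newtheorem{cor}[main]{Corollary}
\newtheorem{lemma}{Lemma}\newtheorem{prop}[lemma]{Proposition}
\title{The classification of Riemannian geodesic orbit manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify, up to local isometry, the Riemannian manifolds all of whose geodesics are
orbits of one-parameter groups of isometries. In particular, we determine all geodesic
orbit metrics on homogeneous spaces of arbitrary compact or reductive groups, and all
geodesic orbit nilmanifolds.
\end{abstract}
\maketitle

\section{Introduction}

A Riemannian manifold is \emph{geodesic orbit} (GO) if every geodesic is an orbit of a
one-parameter group of isometries. An invariant metric on $G/H$ is \emph{$G$-GO} if these
groups can be taken in $G$. The classification problem goes back to Kowalski and
Vanhecke \cite{KV}, who solved it in dimension at most $6$. Gordon \cite{G} singled out
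three basic classes: compact manifolds, homogeneous spaces of noncompact semisimple
groups, and nilmanifolds. The following was known.

\begin{itemize}
\item Compact GO spaces were classified when the Euler characteristic is positive
\cite{AN}, when there are two isotropy summands (Chen and Nikonorov \cite{CN}), and when
$H$ is simple \cite{CNN}. The strongest result, in the recent preprint of Chen, Chen, Yan
and Zhu \cite{CCYZ}, treats all $G/H$ with $G$ compact and \emph{simple}.
\item GO nilmanifolds are at most two-step \cite{G}. They were classified in special
classes, such as groups of Heisenberg type (Riehm \cite{R}) and, more generally,
non-singular nilmanifolds (Nikolayevsky and Ziller \cite{NZ}).
\item For general GO manifolds there are structure theorems \cite{G,N1,GN}.
\end{itemize}

We classify all three basic classes (Theorems A and B) and determine all ways of combining
them (Theorem C). Arbitrary subgroups and representations occur as free parameters, as they
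already do for naturally reductive spaces. We do not discuss when two sets of parameters
give isometric manifolds. The theorem of \cite{CCYZ} is an input to Theorem A, and through
it to Theorem C. Theorem B is independent of it.

\subsection*{Reductive groups}
Let $\h$ be a compactly embedded subalgebra of $\g$, and let $\m\subset\g^*$ be its
annihilator. We describe an invariant metric on $G/H$ by its Hamiltonian
$q(\xi)=\frac12|\xi|^2$, a positive definite form on $\m$. Call a polynomial $f$ on $\m$
\emph{central} if, for every $\xi\in\m$, the differential $df_\xi\in\g/\h$ has a
representative in the coadjoint stabilizer $\g_\xi$. Let $C_d(\g,\h)$ be the space of
central forms of degree $d$. The metric is $G$-GO if and only if $q\in C_2(\g,\h)$
(Lemma \ref{ham}).

In the following table $\s$ is compact and identified with its dual. The forms are defined
on $\b^\perp$, and a subscript on $\xi$ denotes orthogonal projection. In rows 1--4, $\ell$
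is the pairing with a generator of the centre of $\s(\u(n)\oplus\u(p))$, $\u(2n+1)$,
$\so(10)\oplus\so(2)$ and $\s(\u(2n)\oplus\u(1))$ respectively. In row 6, $I$ spans the
centre of $\u(n)$, and $\epsilon$ is $0$ for even $n$ and $1$ for odd $n$.

\begin{center}
\begin{tabular}{clllcl}
 & $\s$ & $\b$ & & linear & quadratic\\ \hline
1 & $\su(n+p)$ & $\su(n)$ & $n>p\ge1$ & $\ell$ & \\
2 & $\so(4n+2)$ & $\su(2n+1)$ & $n\ge2$ & $\ell$ & \\
3 & $\mathfrak e_6$ & $\so(10)$ & & $\ell$ & \\
4 & $\su(2n+1)$ & $\syp(n)$ & $n\ge2$ & $\ell$ & $|\xi_{\su(2n)}|^2$\\
5 & $\syp(n+1)$ & $\syp(n)$ & $n\ge1$ & & $|\xi_{\syp(n)\oplus\syp(1)}|^2$\\
6 & $\so(2n+1)$ & $\su(n)$ & $n\ge3$ & & $|\xi_{\so(2n)}|^2-\frac\epsilon n|\xi_{\R I}|^2$\\
7 & $\so(8+p)$ & $\spin(7)$ & $1\le p\le3$ & & $|\xi_{\so(8)}|^2$\\
8 & $\so(9)$ & $\g_2$ & & & $|\xi_{\so(7)}|^2$\\
9 & $\so(8)$ & $\g_2$ & & & all $G_2$-invariant forms
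\end{tabular}
\end{center}

A \emph{block} of $(\g,\h)$ is a pair $(\s,\b)$, with $\s$ a simple ideal of $\g$ and
$\b\subset\s$ an ideal of $\h$, such that $(\s,\b)$ or its compact dual is isomorphic to a
pair in the table. Its \emph{elementary forms} are the pull-backs of the listed forms under
$\m\to\s^*$. For noncompact $\s$ we take the real and imaginary parts of their
complexifications.

\begin{main}
Let $\g$ be reductive and $\h$ compactly embedded. Then $C_1(\g,\h)$ is spanned by the
centre of $\g$ and the elementary linear forms of the blocks. The space $C_2(\g,\h)$ is
spanned by the restrictions of invariant quadratic forms on $\g^*$, the products of two
elements of $C_1(\g,\h)$, and the elementary quadratic forms of the blocks.
\end{main}

This describes every compact GO manifold, since its isometry group is compact. The second
assertion below was previously known for special families of metrics, for example those
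in \cite{CCW}.

\medskip\noindent\textbf{Corollary.} \emph{If $\g$ is reductive and $(\g,\h)$ has no block,
every $G$-GO metric is naturally reductive. In particular, every left-invariant GO metric on
a compact simple Lie group is naturally reductive.}

\subsection*{Nilmanifolds}
Euclidean spaces $V,Z$ and a linear map $J\colon Z\to\so(V)$ define a metric Lie algebra
$\n=V\oplus Z$, with $Z$ central, $[V,V]\subset Z$ and
$\langle[x,y],z\rangle=\langle J_zx,y\rangle$. Call $(V,Z,J)$ a \emph{model} if there are
orthogonal decompositions
\[
Z=\k\oplus\a\oplus\bigoplus_\alpha Z_\alpha,\qquad V=V_0\oplus\bigoplus_\alpha V_\alpha
\]
as follows. The space $\k$ carries the structure of a compact semisimple Lie algebra for
which its inner product is invariant, and $\a$ is regarded as an abelian Lie algebra. For
$z=w+\sum z_\alpha$ with $w\in\k\oplus\a$,
\[
J_z=\rho(w)\ \text{ on }V_0,\qquad J_z=j_\alpha(z_\alpha)+\tau_\alpha(w)\ \text{ on }V_\alpha .
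\]
Here $\rho$ is any orthogonal representation of $\k\oplus\a$. Each \emph{cell}
$(V_\alpha,Z_\alpha,j_\alpha,\tau_\alpha)$ is of one of four types, and $Z_\alpha$ carries
any inner product invariant under the indicated group $S_\alpha$.

\begin{itemize}
\item[(O)] Either $S_\alpha=G_2$ and $V_\alpha=\R^7\otimes\R^k$ with $k\le2$, or
$S_\alpha=Spin(7)$ and $V_\alpha=\R^8\otimes\R^k$ with $k\le3$. Here $Z_\alpha=\R^7$, and
$j_\alpha$ is the cross product, respectively Clifford multiplication, on the first factor.
The map $\tau_\alpha\colon\k\oplus\a\to\so(k)$ is a homomorphism.
\item[(C)] $S_\alpha=SU(n)$ and $V_\alpha=\C^n$, $n\ge3$. The space $Z_\alpha$ is
$\Lambda^2\C^n$ (skew matrices), or an invariant real form $\R^6$ of it when $n=4$, and
$j_\alpha(z)x=z\bar x$. The map $\tau_\alpha$ vanishes on $\k$ and is any linear map
$\a\to i\R$.
\item[(H)] $S_\alpha=Sp(n)$ and $V_\alpha=\HH^n$, $n\ge2$. The space $Z_\alpha=\Herm$
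consists of the traceless quaternionic Hermitian matrices, and $j_\alpha(z)x=zxi$. The map
$\tau_\alpha$ vanishes on $\k$ and is any linear map $\a\to\syp(1)$.
\item[(Q)] $S_\alpha=Sp(1)$, $V_\alpha=\HH$ and $Z_\alpha=0$. The map
$\tau_\alpha\colon\k\oplus\a\to\syp(1)$ is either any linear map vanishing on $\k$, or any
real multiple of a homomorphism.
\end{itemize}
In (H) and (Q), $S_\alpha$ acts on the left and $\syp(1)$ is the algebra of right
multiplications by $\ImH$.

\begin{main}
A simply connected Riemannian nilmanifold is GO if and only if its metric Lie algebra is
given by a model.
\end{main}

Models without cells are the naturally reductive nilmanifolds. The individual cells go
back to known examples \cite{R,V,N2,NZ}. What is new is that nothing else occurs, together
with the exact rules for combining cells.

\subsection*{The general case}
Let $N$ be the group of a model. Let $B=L/H$ be an $L$-GO space with $\l$ reductive and
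Hamiltonian $q_B$, as in Theorem A. Let $\Psi$ be a linear map from $Z$ to the
$L$-invariant vector fields on $B$ such that
\begin{itemize}
\item $\Psi|_\k$ generates a left action of the simply connected group of $\k$;
\item $\Psi(\a)\subset C_1(\l,\h)$, and $\Psi(Z_\alpha)=0$ for all $\alpha$.
\end{itemize}
Trivialize $T^*N$ by left translations. For $(x,z)\in\n\cong\n^*$ and $p\in T^*B$ put
\begin{equation}\label{coupled}
q=\tfrac12|x|^2+\tfrac12|z|^2+q_B(p)+p(\Psi z).
\end{equation}
When positive definite, this defines a Riemannian manifold $N\times_\Psi B$. The abelian
algebra $\a\oplus\z(\l)$ acts on it by Killing fields, with $\a$ acting by translations of
$N$. A \emph{central quotient} is a local Riemannian quotient by a subalgebra of
$\a\oplus\z(\l)$.

Let $E$ denote $(Spin(7)\ltimes\R^7)/G_2\cong S^7\times\R^7$ with any invariant metric.
This space is known from the theory of Gelfand pairs \cite{Y}.

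\begin{main}
A complete simply connected Riemannian manifold is GO if and only if it is locally isometric
to a Riemannian product of manifolds $E$ and a central quotient of some $N\times_\Psi B$.
Any of the ingredients may be trivial.
\end{main}

\section{Central forms}

The Hamiltonian view of the GO property is known; see \cite{J,CCYZ}.

\begin{lemma}\label{gen}
Let $\h\subset\so(W)$ be a subalgebra and $X$ a polynomial vector field on $W$. If
$X(w)\in\h w$ on a nonempty open set, then this holds everywhere.
\end{lemma}
\begin{proof}
Tangency is a rank condition, so it holds on a dense open set. Let $\bar H$ be the closure
of the group generated by $\h$. The field $X$ kills all $\bar H$-invariant polynomials, so
its flow preserves every $\bar H$-orbit. Fix $w$, and let $\pi$ be the equivariant
retraction of a tubular neighbourhood onto $\bar Hw$. Then $\pi_*X(w')\in\h\,\pi(w')$ for
generic $w'$. As $\bar H$ normalizes $\h$, the spaces $\h v$ with $v\in\bar Hw$ have
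constant dimension. Letting $w'\to w$ gives $X(w)=\pi_*X(w)\in\h w$.
\end{proof}

Lift $df_\xi$ to $\g$ by a fixed linear section. Centrality says that
$df_\xi\cdot\xi\in\h\xi$, so it need only be checked at generic $\xi$. If $Y\in\g_\xi$
represents $df_\xi$, then
\begin{equation}\label{inv}
df_\xi(y\cdot\xi)=\langle y\cdot\xi,Y\rangle=0\qquad\text{whenever }y\in\g,\ y\cdot\xi\in\m .
\end{equation}
In particular central polynomials are $\h$-invariant. We identify $H$-invariant polynomials
on $\m$ with $G$-invariant functions on $T^*(G/H)$, and linear ones with invariant vector
fields. The cotangent lift of a vector field $Y$ is denoted $Y^\sharp$.

\begin{lemma}\label{ham}
An invariant polynomial $f$ satisfies the centrality condition at $\xi$ if and only if its
Hamiltonian field $X_f$ is tangent to the $G$-orbit at $\xi$. Hence a metric is $G$-GO if and
only if $q$ is central, and a central function is preserved by every $G$-invariant vector field.
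\end{lemma}
\begin{proof}
Let $\mu$ be the moment map. For $Y\in\g$, the equality $X_f=Y^\sharp$ at $\xi$ means
$df=d\langle\mu,Y\rangle$ there. Along the fibre this says that $Y$ represents $df_\xi$.
Along the orbit it says that $Y\in\g_\xi$. When it holds, the trajectory is $\exp(tY)\xi$,
because $X_f$ is invariant. Finally, a function whose field is tangent to the orbits
Poisson commutes with all invariant functions.
\end{proof}

\section{Proof of Theorem A}

We use two results.

\smallskip\noindent\textbf{The simple case} (main theorem of \cite{CCYZ}, in our notation).
\emph{Let $\g$ be compact simple and $\h$ the Lie algebra of a closed subgroup. The
$G$-GO Hamiltonians are exactly the positive definite linear combinations of $|\xi|^2$, the
squares of the elementary linear forms, and the elementary quadratic forms of the blocks.}

\smallskip
Since $|\xi|^2\in C_2$, this determines $C_2$. A linear form is central if and only if its
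square is, and the only forms of rank one in these families are multiples of $\ell^2$. So
Theorem A holds in this case. Pull-backs of central forms of $(\s,\b)$ are central by
definition, so all the forms listed in Theorem A are central for every $(\g,\h)$.

\smallskip\noindent\textbf{Knop's theorem} (\cite[\S6]{K}; see also \cite[\S1]{L}).
\emph{Let $G$ be a connected complex reductive group with Cartan subalgebra $\t$, let $H$ be
a reductive subgroup, and put $X=G/H$. Let $R$ be the image of $\C[\g^*]^G$ in
$\C[T^*X]^G$, and $\tilde R$ its integral closure there. There are a subspace
$\c\subset\t^*$ and a finite crystallographic reflection group $\Gamma\subset GL(\c)$,
consisting of restrictions of elements of the Weyl group, such that
$\tilde R\cong\C[\c]^\Gamma$ as graded $\C[\g^*]^G$-algebras. Moreover $\C[T^*X]$ is
faithfully flat over $\tilde R$.}

\smallskip
If $f\in\C[T^*X]^G$ is algebraic over $R$, then $rf\in\tilde R$ for some $0\ne r\in R$, and
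faithful flatness gives $f\in\tilde R$.

\subsection*{Step 1: $G$ compact and $H$ closed}
Take $H$ connected and identify $\g^*$ with $\g$. Let $\xi\in\m$ have centralizer of minimal
dimension. Near $\xi$, the space $\m$ lies in the orbit-type stratum of $\xi$, whose tangent
space is $\z(\g_\xi)\oplus[\g,\xi]$. Hence $[\g_\xi,\g_\xi]\subset\m^\perp=\h$. The gradients
at $\xi$ of the invariant polynomials span $\z(\g_\xi)$. So $f$ is central if and only if
$df$ lies generically in the span of their differentials on $\m$, that is, if and only if $f$ is
algebraic over $R$. Therefore
\[
C_d(\g,\h)\otimes\C\cong S^d(\c^*)^\Gamma .
\]

Write $\g=\bigoplus\g_i$ with each $\g_i$ simple or one-dimensional. Let $U_i\subset\c^*$
consist of the forms that factor through the projection $\c\to\t_i^*$. Each $U_i$ is
$\Gamma$-stable, and $\sum U_i=\c^*$. Since $\Gamma$ is a reflection group,
$\c^*=(\c^*)^\Gamma\oplus\bigoplus A_c$, where the $A_c$ are nontrivial, irreducible,
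self-dual and pairwise non-isomorphic. Thus each $A_c$ lies in some $U_i$, and
\[
(\c^*)^\Gamma=\sum U_i^\Gamma,\qquad
S^2(\c^*)^\Gamma=S^2\big((\c^*)^\Gamma\big)\oplus\bigoplus S^2(A_c)^\Gamma .
\]
An invariant lying in $S(U_i)$ is integral over $\C[\g_i^*]^{G_i}$. The corresponding
polynomial on $\m$ therefore depends only on the component $\xi_i$. This component ranges
over the annihilator of $\h\cap\g_i$ in $\g_i^*$, and by the criterion above the polynomial
is central for $(\g_i,\h\cap\g_i)$. Ideals of $\h\cap\g_i$ are ideals of $\h$, so the simple
case finishes this step.

\subsection*{Step 2: $G$ compact and $H$ not closed}
Let $\bar\h$ be the Lie algebra of the closure $\bar H$. We use induction on
$\dim\bar\h/\h$. Choose $0\ne e\in\bar\h$ orthogonal to $\h$. It lies in $\z(\bar\h)$. Put
$\h^+=\h+\R e$, so that $\m=\m^+\oplus\R e$. The subalgebras $\h^+$, $\h$ and $[\h,\h]$ have
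the same blocks.

Suppose first that the linear form $e$ is central for $(\g,\h)$. The principal isotropy
algebras of $\bar H$ on $\m$ and on $[\h,\h]^\perp=\m\oplus\z(\h)$ are the same. Being
conjugate, they all have the same projection to $\z(\bar\h)$. By centrality this projection
contains some $e'\equiv e\pmod\h$. Then $e'\in C_1(\g,[\h,\h])$, to which Step 1 applies.
Restricting to $\m$ shows that $e$ has the required form.

Now let $f\in C_d(\g,\h)$. Its restriction to $\m^+$ is central for $\h^+$. By induction we
may subtract a form of the required kind and assume $f=e\lambda$. This settles $d=1$. Let
$d=2$ and $\lambda\neq0$. If $\lambda$ is proportional to $e$, then $e$ is central. Otherwise
$df_\xi=\lambda(\xi)e\ne0$ at generic $\xi\in\m^+$, so some element of $e+\h$ fixes $\xi$. It
also fixes $\xi+te$, and again $e$ is central. Then $\lambda=f/e$ is central by
Lemma \ref{gen}, so $f\in C_1\cdot C_1$.

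\subsection*{Step 3: $\g$ reductive}
Choose an involution of $\g$ that fixes $\h$ and $\z(\g)$ pointwise and is a Cartan involution
on $[\g,\g]$. Let $\u\supset\h$ be the compact dual. Generic centrality is a rank condition
depending only on the complexified pair. Hence $C_d(\g,\h)\otimes\C=C_d(\u,\h)\otimes\C$. A
simple ideal of $\u$ containing a nonzero ideal of $\h$ is stable under the involution, so
the blocks of the two pairs correspond. \qed

\begin{proof}[Proof of the Corollary]
Without blocks, $q$ is the restriction of an invariant form $\hat q$ on $\g^*$. Then
$\{d\hat q_\xi:\xi\in\m\}$ is an invariant complement to $\h$, all of whose elements generate
geodesics. This is natural reductivity. For a left-invariant metric on a compact simple group
$F$, the isometry algebra is $\f\oplus\k$ with $\k\subset\f$, and $\h$ is the diagonal copy of
$\k$ \cite{OT}. It meets every simple ideal trivially, so there is no block.
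\end{proof}

\section{Linear groups with the same orbits}

For the general problem of linear groups with equal invariants, see \cite{So}. We prove the
case we need.

\begin{lemma}\label{orb}
Let $H\subsetneq\hat H\subset SO(U)$ be compact connected irreducible groups with the same
orbits. Then one of the following holds:
\begin{enumerate}
\item $H$ is transitive on the unit sphere;
\item $(\h,\hat\h)$ is $(\g_2\oplus\so(2),\so(7)\oplus\so(2))$ on $\R^7\otimes\R^2$, or
$(\spin(7)\oplus\so(k),\so(8)\oplus\so(k))$ on $\R^8\otimes\R^k$ with $k=2,3$;
\item $\hat\h=\h\oplus\u(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\hat\h=\h+\hat\h_x$ for all $x$. If $\h\supset[\hat\h,\hat\h]$, then (3) holds.
Otherwise write $\hat\h=\s\oplus\r$ with $\s$ a simple ideal not contained in $\h$. Let
$\s_1$ be the projection of $\h$ to $\s$.

Suppose $\s_1=\s$. Then $\h$ has an ideal $\{y+\theta y:y\in\s\}$ with
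$\theta\colon\s\to\r$ nonzero. Its Casimir operator is scalar on the irreducible $H$-module
$U$. But $U\otimes\C$ contains a tensor product of two nontrivial irreducible modules of this
ideal. Such a product is reducible, and the Casimir operator is strictly largest on its
Cartan component. So $\s_1\ne\s$.

Write $U=\operatorname{Hom}_\F(\F^k,U_0)$, where $U_0$ is an irreducible $\s$-module with
commutant $\F$, and $\r$ acts on $\F^k$. The map $x\mapsto P=xx^*$ is $\r$-invariant. Hence
\begin{equation}\label{fac}
\s=\s_1+\s_P
\end{equation}
for every positive semidefinite Hermitian operator $P$ on $U_0$ of rank at most $k$.

Suppose $\dim_\F U_0=1$, so that $\s=\syp(1)$. As $\dim\s_1\le1$, each $\hat\h_x$ projects
onto $\s$, so $\s x\subset\r x$ for all $x$. Thus $U$ is an irreducible quaternionic
$\r$-module. If $x$ is a highest weight vector of weight $\lambda$, then $\s x$ contains a
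vector of weight $-\lambda$, so $2\lambda$ is a root. Only long roots of type $C_n$, $n\ge1$,
are twice a weight. Hence $\r=\syp(k)$ and (1) holds.

Suppose $\dim_\F U_0>1$. By Onishchik \cite{O}, if a compact simple algebra $\s$ is the sum
of two proper subalgebras, then up to an automorphism they contain as ideals the two
members of one of the following pairs:
\begin{align*}
\s=\su(2n),\ n\ge2:&\quad \syp(n)\ \text{ and }\ \su(2n-1);\\
\s=\so(7):&\quad \g_2\ \text{ and one of }\ \so(6),\ \so(5);\\
\s=\so(2n),\ n\ge4:&\quad \so(2n-1)\ \text{ and one of }\ \su(n),\ \syp(n/2),\\
&\quad \spin(7)\ (n=4),\ \spin(9)\ (n=8).
\end{align*}
All these ideals are simple of rank at least $2$. By \eqref{fac} with $P$ of rank one, the
principal isotropy algebra of $U_0$ contains one of them. By the tables of \cite{HH}, the
irreducible real representations of these $\s$ whose principal isotropy algebra has a simple
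ideal of rank at least $2$ are, up to automorphisms, the standard ones (including
$\su(4)=\so(6)$ on $\R^6$), $\spin(7)$ on $\R^8$, and $\spin(10)$ on $\C^{16}$. The last has
isotropy $\su(4)$, which is too small. So $\s$ is transitive on the sphere of $U_0$, and
$k=1$ gives (1).

If $k\ge2$, take $P$ of maximal rank with distinct nonzero eigenvalues. Then $\s_P$ lies in
$\s(\u(1)\oplus\u(1)\oplus\u(2n-2))$ for $U_0=\C^{2n}$, lies in $\su(3)$ for $\spin(7)$, and
equals $\so(d-k)$ (or $0$) for $U_0=\R^d$. Onishchik's list leaves only $(d,k)=(7,2)$ with
$\s_1=\g_2$, and $(d,k)=(8,2),(8,3)$ with $\s_1=\spin(7)$. Irreducibility of $H$ now gives (2).
\end{proof}

For a compact connected irreducible $H\subset SO(U)$, let $\hat\h$ be the algebra of all skew
maps tangent to the orbits. It is the Lie algebra of the largest group with the same orbits.
The groups transitive on spheres are $SO(n)$, $U(n)$, $SU(n)$, $Sp(n)$, $Sp(n)U(1)$,
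$Sp(n)Sp(1)$, $G_2$, $Spin(7)$ and $Spin(9)$. We also have
\[
\so(2n)=\u(n)\oplus\Lambda^2\C^n,\qquad \so(4n)=\syp(n)\oplus\syp(1)\oplus(\Herm\otimes\ImH),
\]
where $a\otimes u$ acts by $x\mapsto axu$. Lemma \ref{orb} therefore gives the following.

\begin{lemma}\label{list}
A nontrivial irreducible $H$-submodule of $\hat\h$ is a simple ideal of $\h$, or lies in one of
these modules:
\begin{itemize}
\item[(o)] $\R^7$, for $\h=\g_2\oplus\so(k)$ on $\R^7\otimes\R^k$, $k\le2$, or
$\h=\spin(7)\oplus\so(k)$ on $\R^8\otimes\R^k$, $k\le3$;
\item[(c)] $\Lambda^2\C^n$, for $\h=\su(n)$ or $\u(n)$ on $\C^n$, $n\ge3$;
\item[(h)] $\Herm\otimes\ImH$, for $\h=\syp(n)\oplus\c$ on $\HH^n$, with $n\ge2$ and $\c\subset\syp(1)$;
\item[(p)] the plane $\c^\perp\subset\syp(1)$, for $\h=\syp(n)\oplus\c$ on $\HH^n$, with $n\ge1$ and $\dim\c=1$;
\item[(s)] $\Lambda^3\R^9$, for $\h=\spin(9)$ on $\R^{16}$.
\end{itemize}
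The centralizer of $\h$ in $\hat\h$ is abelian unless $\h=\syp(n)$ on $\HH^n$.
\end{lemma}

\section{Proof of Theorem B}

Let a compact connected group $H$ act orthogonally on $V$ and $Z$, with $J$ equivariant.
Call $(V,Z,J)$ \emph{admissible} for $H$ if $J_zx\in\h_zx$ for all $x,z$. By Gordon \cite{G},
a simply connected nilmanifold is GO if and only if it is at most two-step and its triple
is admissible for the connected group of orthogonal automorphisms. So Theorem B follows
from the next two results.

\begin{lemma}\label{suff}
A model has a Lie algebra $\d=\k\oplus\d'$ acting by skew derivations, with the following
properties. On $\k\oplus\a\subset Z$, the ideal $\k$ acts by the adjoint action and $\d'$ acts
trivially. For all $x,z$ there is $D\in\d$, with the same $\k$-component as $z$, such that
$Dz=0$ and $Dx=J_zx$.
\end{lemma}
\begin{proof}
Let $\k\oplus\a$ act on itself by the adjoint action, on $V_0$ by $\rho$, and on cells (O) by
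$\tau_\alpha$. On a cell (Q) where $\tau_\alpha$ is a multiple of a homomorphism, let it act by
that homomorphism. Let it act trivially elsewhere. Let $\s_\alpha$ act on
$V_\alpha\oplus Z_\alpha$, using $\u(n)$ instead of $\su(n)$ in type (C) with $n$ odd. These
actions commute and are by skew derivations. Put $\d'=\a\oplus\bigoplus\s_\alpha$.

Let $z=w+\sum z_\alpha$. The derivation $w$ kills $z$. After subtracting it from $J_z$, we must
show on each cell that $j_\alpha(z_\alpha)+u$ is tangent to the orbits of the stabilizer of
$z_\alpha$ in $\s_\alpha$. Here $u=0$ in type (O), and $u$ is multiplication by an imaginary
scalar otherwise.

In type (O) with $z_\alpha\ne0$, the stabilizer is $SU(m)$ with $m=3$ or $4$. It acts on
$\R^7=\C^3\oplus\R$ or $\R^8=\C^4$, and $j_\alpha(z_\alpha)$ is a multiple of $i$ on $\C^m$
and zero on $\R$. Any $k\le m-1$ vectors of $\C^m$ lie in a hyperplane, on which $i$ agrees
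with an element of $\su(m)$.

In the other types put $z_\alpha$ in normal form. Then $V_\alpha$ is an orthogonal sum of
copies of $\HH$, together with one copy of $\C$ in type (C) with $n$ odd. Each summand is
preserved by $j_\alpha(z_\alpha)+u$. The stabilizer contains a factor $Sp(1)$ or $U(1)$ for each
summand, transitive on its spheres.
\end{proof}

\begin{prop}\label{nil}
Every admissible triple is a model. One can choose $\k$ and the $Z_\alpha$ to be sums of
nontrivial irreducible $H$-submodules. Given an orthogonal decomposition $V=\bigoplus U_i$ into
irreducibles, one can arrange that $V_0$ contains each $U_i$ that is the adjoint module of a
simple ideal of $\h$.
\end{prop}
\begin{proof}
We may let $H$ act trivially on $\ker J$, since this only enlarges stabilizers. Decompose
$Z=\bigoplus W_j$ orthogonally into irreducibles. Then $J$ is injective on the sum of the
nontrivial $W_j$. Changing the sign of a component $z_j$ of $z$ does not change $\h_z$ (a
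device used in \cite{CN}). Hence
\begin{equation}\label{star}
J_{z_j}x\in\h_zx\qquad\text{for all }x\in V,\ z\in Z\text{ and all }j.
\end{equation}
In particular $J$ preserves each $U_i$. Let $J^i$ be its restriction and $\h_i$ the image of $\h$
in $\so(U_i)$. Then $J^i(Z)\subset\hat\h_i$, so Lemma \ref{list} applies. Case (s) is excluded
by \eqref{star}, because $Spin(9)$ has finite principal isotropy on $\Lambda^3\R^9$ \cite{HH}.

Call $U_i$ \emph{special} if $J^i(Z)$ contains a nonzero submodule of a module (o), (c) or (h).
It then determines a simple ideal $\s=\g_2$, $\spin(7)$, $\su(n)$ or $\syp(n)$ of $\h$. This is
the only simple ideal of rank at least $2$ acting on $U_i$, and it determines the case.

\smallskip\noindent\emph{Step 1: special summands.}
Fix such an $\s$. Let $V_\s$ be the sum of the special $U_i$ with ideal $\s$. Let $Z_\s$ be the
sum of the $W_j\not\cong\s$ on which $\s$ acts nontrivially. By Lemma \ref{list}, $J(Z_\s)$
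vanishes on all $U_i$ outside $V_\s$. We shall use the following fact.

\smallskip
(F) \emph{No nonzero element of a module {\rm(o), (c)} or {\rm(h)} annihilates the map
$x\mapsto xx^*$.}

\smallskip\noindent
Indeed, the elements that do form a submodule under $G_2$, $Spin(7)$, $U(n)$ or $Sp(n)Sp(1)$
respectively. The module is irreducible under that group and contains an element that moves a line.

\emph{Case} (o). Write $V_\s=\R^d\otimes\R^k$ with $d=7$ or $8$. Each $W_j\subset Z_\s$ is
$\R^7$ and acts by $J_z=j(z)\otimes T$, where $j$ is as in (O) and $T\ne0$ is real diagonal.
For a unit vector $z\in\R^7$, the algebra $\h_z$ acts on the subspace $\C^m\otimes\R^k$ of complex
$m\times k$ matrices through $\su(m)\oplus\so(k)$, where $m=3$ or $4$. So for every such
matrix $x$ we have
\[
ixT=Dx+xD'\qquad\text{for some }D\in\su(m),\ D'\in\so(k).
\]
For $P=x^*x$ this gives $i[P,T]=[P,D']$. If $x$ is real, the left side is imaginary and the
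right side real. So $T$ commutes with all such $P$ and is scalar. If $k\ge m$, then
$\det(xx^{\mathsf T})$ is a nonzero invariant of $\su(m)\oplus\so(k)$ that is not killed by
$x\mapsto ix$. Thus $k\le m-1$. Injectivity of $J$ now gives $Z_\s=\R^7$.

\emph{Cases} (c) \emph{and} (h). Suppose $V_\s$ contains two summands $U_1,U_2\cong\F^n$. Choose
$z\in Z_\s$ with $J^1_z\ne0$. The function $|x^*y|^2$ on $U_1\oplus U_2$ is $H$-invariant, so
$(J^1_z,J^2_z)$ kills it. It is also invariant under unit scalars acting on $U_2$ alone.
Averaging over these replaces $J_z^2$ by $0$. So $J^1_z$ annihilates $xx^*$, contrary to (F).
Hence $V_\s=\F^n$.

In case (c) it follows that $Z_\s$ is $\Lambda^2\C^n$, or $\R^6$ with $n=4$. In case (h),
$Z_\s=\Herm\otimes Y$ for a subspace $Y\subset\ImH$. If $\dim Y\ge2$, we may assume $i,j\in Y$
and take
\[
z=(E_{11}-E_{22})\otimes i+2(E_{12}+E_{21})\otimes j .
\]
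As a map $\ImH\to\Herm$, this has distinct singular values. So its stabilizer has no
$\syp(1)$-component, commutes with $E_{11}-E_{22}$, and preserves $e_1\HH$. But
$J_ze_1=e_1i+2e_2j$, a contradiction. So we may take $Y=\R i$. The algebra $\c$ preserves $Y$
and is therefore abelian.

In all three cases, \emph{no $W_j$ is isomorphic to $\s$}. Otherwise, the stabilizer of a
regular element of $W_j$ acts on $Z_\s$ through an abelian algebra. For generic $z\in Z$ the
algebra $\h_z$ then acts trivially on $Z_\s$, so it lies in the ideal complementary to $\s$.
It therefore annihilates $xx^*$ on $V_\s$. By \eqref{star} so does $J(Z_\s)$, contrary to (F).

Thus $\s$ acts trivially on $Z_\s^\perp$. So $J(Z_\s^\perp)$ acts on $V_\s$ through an equivariant
map $\tau_\s$ into the commutant $\so(k)$, $i\R$ or $\syp(1)$. In cases (c) and (h), $[\h,\h]$ acts
trivially on this commutant, so $\tau_\s$ vanishes on every $W_j$ that is the adjoint module of a
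simple ideal.

\smallskip\noindent\emph{Step 2: rigid summands.}
Call $U_i$ \emph{quaternionic} if it can be identified with $\HH^n$, $n\ge1$, so that
$\h_i=\syp(n)\oplus\c$ and $J^i(Z)\subset\syp(1)$. Call $U_i$ \emph{rigid} if it is neither
quaternionic nor special of type (c) or (h). If $U_i$ is rigid and $\h_i=\syp(n)\oplus\c$ on
$\HH^n$, then $J^i(Z)\supset\syp(n)$. So $Z$ contains the adjoint module of $\syp(n)$, and
\begin{equation}\label{tor}
\text{for generic $z$, the projection of $\h_z$ to $\syp(n)$ lies in a Cartan subalgebra.}
\end{equation}

We claim that \emph{on a rigid $U_i$ the space $J^i(Z^H)$ is commutative and case {\rm(p)} does not
occur}. By Lemma \ref{list}, only $\h_i=\syp(n)\oplus\c$ with $\dim\c\le1$ needs attention. Let $z$
be generic, and suppose $J^i_{z_j}$ is right multiplication by $u$. Restrict to a quaternionic line
on which the Cartan subalgebra in \eqref{tor} acts by left multiplication by $\R i$. Then
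\eqref{star} gives $u\in\R x^{-1}ix+\c$ for all $x\in\HH\setminus0$. So $u\in\c$, which proves the claim.

Let $Z^\flat$ be the orthogonal complement of all the $Z_\s$. Suppose a nontrivial
$W_j\subset Z^\flat$ acts nontrivially on a rigid $U_i$. By the claim, $W_j$ is the adjoint module of
a simple ideal $\f$ of $\h$. Identify $W_j$ with $\f$ and write $\h=\f\oplus\h'$. On each rigid $U_i$
on which $W_j$ acts nontrivially, $J^i|_{W_j}$ is $c_i\neq0$ times the action of $\f$. By
Lemma \ref{list} and Step 1, $Z=\f^{\oplus r}\oplus Z''$, where $\f$ acts trivially on $Z''$.

We claim that \emph{$r=1$ and all these $c_i$ are equal}. Take $z$ generic, with component $z''$ in
$Z''$, and let $\t\subset\f$ be the centralizer of $z_j$. We first show that for these $i$,
\begin{equation}\label{free}
\text{the stabilizer in $\t\oplus\h'_{z''}$ of a generic $x_i\in U_i$ lies in $\h'$.}
\end{equation}
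If $\f$ acts nontrivially on the $\h'$-invariant polynomials on $U_i$, finitely many of them (complex
valued) are $\t$-weight vectors whose weights span $\t_\C^*$. Then \eqref{free} holds wherever none
of these vanishes. Otherwise $\h'$ and $\h$ have the same orbits in $U_i$. By Lemma \ref{orb},
$U_i=\HH^n$, with $\h'$ acting as $\syp(n)$ and $\f$ as $\syp(1)$. As in \eqref{tor},
$\t\oplus\h'_{z''}$ acts through an abelian algebra. So its generic stabilizer acts trivially on
$U_i$, and hence lies in $\h'$.

Now take $x=\sum x_i$ generic, and choose $D\in\h_z$ with $Dx=J_{z_j}x$. Then $D-c_iz_j$ lies in
$\t\oplus\h'_{z''}$ and kills $x_i$. By \eqref{free}, the $\f$-component of $D$ is $c_iz_j$. So the
$c_i$ are equal. If $r\ge2$, this component would commute with two generic elements of $\f$ and
vanish. So $r=1$.

\smallskip\noindent\emph{Step 3: the model.}
Let $\k$ be the sum of the nontrivial $W_j\subset Z^\flat$ that act nontrivially on some rigid
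summand. Transport the bracket of $\f$ to $W_j$ by $z\mapsto c_iz$. Let $\a$ be the orthogonal
complement of $\k$ in $Z^\flat$. By Step 2, $J^i$ is a representation of $\k\oplus\a$ on every
rigid $U_i$. Let $V_0$ be the sum of the rigid non-special summands. By Step 1, each $(V_\s,Z_\s)$
is a cell (O), (C) or (H).

Let $U_i=\HH^n$ be quaternionic, and suppose $J^i(\k)\ne0$. Then $\syp(1)$ is isomorphic, as an
$H$-module, to a simple ideal of $\k$. That ideal occurs only once in $Z$, so $J^i$ is a multiple of a
homomorphism. Whether or not $J^i(\k)=0$, the summand $U_i$ thus splits into $n$ cells (Q). The
inner products have the required invariance because they are $H$-invariant. Finally, an adjoint
module is neither special nor quaternionic, so it lies in $V_0$.
\end{proof}

\section{Proof of Theorem C}

For a two-step group $N$, an $N$-invariant Hamiltonian $q$ on $T^*(N\times B)$ induces on
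$V\times Z\times T^*B$ the equations
\begin{equation}\label{euler}
\dot x=J_z\,\partial q/\partial x,\qquad\dot z=0,\qquad\dot p=X_{q(x,z,\cdot)}(p).
\end{equation}

\subsection*{Sufficiency}
Let $\d$ from Lemma \ref{suff} act on $N$ by automorphisms, and let its ideal $\k$ act
simultaneously on $B$ through $\Psi$. By Lemma \ref{ham}, $q_B$ and $\Psi(\a)$ are preserved. So
$(\n\rtimes\d)\oplus\l$ preserves \eqref{coupled}. The equations are $\dot x=J_zx$, $\dot z=0$ and
\[
\dot p=(\Psi z_\k)^\sharp+(\Psi z_\a)^\sharp+X_{q_B}.
\]
The element $D$ of Lemma \ref{suff} accounts for $\dot x$ and for the first term of $\dot p$. The
other two terms are tangent to the $L$-orbits. So $N\times_\Psi B$ is GO. The algebra
$\a\oplus\z(\l)$ is central in this symmetry algebra, so the property passes to central quotients.

For $E$ we have $V=0$ and $B=S^7$. For fixed $z$, the Hamiltonian has degree at most $2$ in $p$ and
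is invariant under a subgroup $SU(4)\subset Spin(7)$ fixing $z$. By row 1 of the table, all
invariant linear and quadratic forms on $SU(4)/SU(3)$ are central. So $E$ is GO. Products of GO
manifolds are GO. Finally, local Killing fields of a complete simply connected analytic manifold
extend globally.

\subsection*{Necessity}
Let $M=G/H$ be simply connected and GO, with $G$ the full connected isometry group. Then $H$ is
compact and connected. We use induction on $\dim M$.

\smallskip\noindent\emph{Step 1: the structure of $\g$} (compare \cite{N1,GN}).
By Lemma \ref{ham}, every $G$-invariant vector field is Killing, so it belongs to $\z(\g)$. Hence
the normalizer of $\h$ is $\h+\z(\g)$, and its elements act semisimply on $\g$.

Let $\n$ be the nilradical. It is at most two-step \cite{G,N1}. An $H$-invariant complement to $\n$
in the radical commutes with $\h$, so the radical lies in $\h+\n$. Choose an $H$-invariant Levi
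factor $\s$ and put $\l=\s+\h$. Then $\l$ is reductive \cite[\S2]{N1}, and $\g=\l+\n$. The centre of
$\l$ normalizes $\h$, so $\g$ is a completely reducible $\l$-module. An element of $\n^H$ acts both
nilpotently and semisimply, so $\n^H\subset\z(\g)$. In particular the nilpotent ideal $A=\l\cap\n$ of
$\l$ is central in $\g$, and $A\cap\h=0$.

Let $N$ be the simply connected group of $\n$, let $L$ be the connected subgroup of $\l$ with its Lie
topology, and put $B=L/H$. The group $N\rtimes L$ acts on $N\times B$. The map $\n\rtimes\l\to\g$ has
the central kernel $A^-=\{(a,-a):a\in A\}$. Thus
\[
\m=\{(\nu,\xi)\in\n^*\oplus T_o^*B:\ \nu|_A=\xi|_A\}.
\]
By \eqref{inv}, $q$ is $L$-invariant on the $L$-submodule $A^\perp\subset\n^*$. Let $V\subset A^\perp$
be the annihilator of $\z(\n)$, and let $Z'$ be its $q$-orthogonal complement in $A^\perp$. Let
$Z_A\cong A^*$ be an $L$-invariant complement to $A^\perp$, with any inner product, declared orthogonal
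to $A^\perp$. This identifies $\n$ with $\n^*=V\oplus Z$, where $Z=Z'\oplus Z_A$ is the centre, and it
identifies $A$ with $Z_A$. The group $L$ acts by orthogonal automorphisms, and $V^H=0$.

\smallskip\noindent\emph{Step 2: the tangency conditions.}
Extend $q$ to an invariant function on $T^*(N\times B)$ that is independent of $z_A$:
\[
q=\tfrac12|x|^2+\tfrac12|z'|^2+q_B(p)+p(\Phi x)+p(\Psi z').
\]
Here $\Phi$ and $\Psi$ are $L$-equivariant linear maps to vector fields on $B$. Since $A^-$ is central,
the extension satisfies the centrality condition at all points of $\m$. So the field \eqref{euler} is
tangent to the $L$-orbits along $\Sigma=\{z_A=\mu_A(p)\}$, where $\mu_A$ is the moment map of $A$ on $T^*B$.

At $x=0$ tangency forces $\dot x=0$. Hence $J_{z'+\mu_A(\xi)}\Phi^*\xi=0$ for all $z'\in Z'$ and
$\xi\in T_o^*B$. The map $\mu_A\colon T_o^*B\to Z_A$ is onto. Polarizing, we get $J_Z\Phi^*\eta=0$, and so
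$\Phi^*\eta=0$, whenever $\mu_A(\eta)=0$. Thus the $H$-map $\Phi^*\colon T^*_oB\to V$ factors through a
trivial module. As $V^H=0$, we conclude that $\Phi=0$.

Decompose $Z'=\bigoplus W_j$ orthogonally into irreducible $L$-modules. Changing the signs of components,
we obtain for all $z\in Z'$, $x\in V$ and $p\in T^*B$:
\begin{align}
\big(J_{z_j}x,\ (\Psi z_j)^\sharp(p)\big)&\in\l_z\cdot(x,p),\label{Tj}\\
\big(J_{\mu_A(p)}x,\ X_{q_B}(p)\big)&\in\l_z\cdot(x,p).\label{T0}
\end{align}
The velocities of the covectors $p\in T_o^*B$ with $\mu_A(p)=0$ span a complement to $A\cdot o$, and $A$
acts trivially on $\n$. So \eqref{T0} gives
\begin{equation}\label{same}
\l=\h+\l_\nu\qquad\text{for all }\nu\in\n .
\end{equation}
(The same factorization is basic for Gelfand pairs \cite{Y}.) Thus $H$ and $L$ have the same orbits in
$\n$. Each $\l_z$ is transitive on $B$, and it is reductive because $L$ acts orthogonally. By \eqref{Tj},
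$\Psi z_j\in C_1(\l_z,\h_z)$.

\smallskip\noindent\emph{Step 3: the map $\Psi$.}
Let $W=W_j$ be nontrivial with $\Psi(W)\ne0$. We claim that \emph{either $\Psi(W)$ is the space of vector
fields of a simple ideal of $\l$, or $M$ has a Riemannian factor $E$.}

Write $\l=\l'\oplus\l''$, where $\l''$ is the kernel on $W$. Take $0\ne z\in W$, and apply Theorem A to
$\l_z=\l'_z\oplus\l''$. Suppose that every block of $(\l_z,\h_z)$ having a linear form lies in $\l''$.
These are then blocks of $(\l,\h)$, so $\Psi z$ is the sum of a field from $\l$ and an $L$-invariant
field. By irreducibility the same holds on all of $W$. As $W$ is nontrivial, the first alternative follows.

Otherwise such a block lies in $\l'_z$. Then $\h\cap\l'$ is a nonzero ideal of $\h$. It has no fixed
vectors in $W$, which is $H$-irreducible by \eqref{same}, and it acts trivially on $\l''$. Evaluating
$\Psi$ at $o$ embeds $W$ in $\l/\h$, and hence in $\l/(\h+\l'')=\l'/\h'$, where $\h'$ is the projection
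of $\h$ to $\l'$. By \eqref{same}, $\l'\subset\hat\h'\subset\so(W)$.

In Lemma \ref{list}, a listed module contains a copy of $U$ itself only for $\g_2$ on $\R^7$, and
possibly in case (c) with $n=3$. This follows from dimensions and, in cases (h) and (p), from the
action of $-1\in Sp(n)$. In the case $n=3$ we get $\l'=\so(6)$ and $\l'_z=\so(5)$, which has no block
with a linear form. So $\l'=\so(7)$, $W=\R^7$ and $\h=\g_2\oplus(\h\cap\l'')$. Locally
$B=S^7\times B''$, and $\Psi(W)$ consists of vector fields on $S^7$.

Let $U$ be an irreducible summand of $V$, or one of the other $W_j$, on which $\l'$ acts nontrivially.
By \eqref{same} and Lemma \ref{list}, $U$ is $\R^7$ or $\R^7\otimes\R^2$. In neither case does $\so(U)$
contain the $\so(7)$-module $\R^7$. Since $J(W)$ preserves all submodules of $V$ by \eqref{Tj}, it
follows that $J(W)=0$.

If such a $U$ exists, choose $u\in U$ so that the common stabilizer of $z$ and $u$ projects into
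$\so(5)\subset\so(7)$. By \eqref{Tj}, $\Psi z$ is then a nonzero central linear form on
$S^7=Sp(2)/Sp(1)$. This contradicts Theorem A. So no such $U$ exists, and
$\g=(\so(7)\ltimes\R^7)\oplus\g''$, compatibly with the splitting of $\h$. The two summands of $T_oM$ are
orthogonal, because $G_2$ acts trivially on the second and without fixed vectors on the first. Thus
$M=E\times M''$, which proves the claim.

\smallskip\noindent\emph{Step 4: conclusion.}
A factor $M''$ is again GO, so by induction we may assume that the first alternative always holds. Let
$\f$ be the sum of the simple ideals that occur. It is compact. Write $\l=\f\oplus\l_B$. Extend $\Psi$ by
zero on $Z_A$ and write $\Psi=\Psi_0+\Psi_1$. Here $\Psi_0$ vanishes on $(Z^L)^\perp$ and has $L$-invariant
values, while $\Psi_1\colon Z\to\f$ is onto and vanishes on $Z^L$.

For generic $z$ we have $\l_z\subset\t\oplus\l_B$, where $\t$ is a Cartan subalgebra of $\f$. By
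\eqref{same}, a torus acts transitively on the quotient of the adjoint group of $\f$ by the image of $H$.
This quotient has finite fundamental group, so it is a point. Hence $\l_B$ is transitive on $B$. The
algebra $\f\oplus A$ acts faithfully by $\l_B$-invariant fields, and a nonzero invariant field has no
zeros. So its moment map $(\mu_\f,\mu_A)$ maps each fibre of $T^*B$ onto $\f^*\oplus A^*$.

Let $\chi$ be $q_B$, or a function $p(\Psi_0w)$ with $w\in Z$. By \eqref{Tj} and \eqref{T0},
$X_\chi(p)=(y+y')\cdot p$ with $y\in\t$ and $y'\in\l_B$. Both $X_\chi$ and $\l_B$ preserve $\mu_\f$, so $y$
fixes $\mu_\f(p)$. For generic $p$ this forces $y=0$. By Lemma \ref{gen}, $\chi$ is central for
$(\l_B,\h\cap\l_B)$.

Identify $\f^*$ with $\f$, and put
\[
V^+=V\oplus\f,\qquad J^+_z=(J_z,\ \operatorname{ad}\Psi_1z).
\]
The map $(x,z,p)\mapsto(x,\mu_\f(p),z)$ from $\Sigma$ to $V^+\times Z$ is equivariant and onto. It carries
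the field \eqref{euler} to the field $\dot v=J_z^+v$, $\dot z=0$. So $(V^+,Z,J^+)$ is admissible for the
closure of the image of $L$.

By Proposition \ref{nil}, this triple is a model with $\f\subset V_0$ and $Z^L\subset\a$. Deleting $\f$ from
$V_0$ makes $(V,Z,J)$ a model. Since $\f\subset V_0$, the map $\Psi_1$ vanishes on the $Z_\alpha$ and is a
homomorphism from $\k\oplus\a$ onto $\f$. It therefore kills $\a$. The map $\Psi_0$ vanishes on $\k$ and on
the $Z_\alpha$. So $\Psi$ has all the required properties with respect to $\l_B$.

Finally add $\frac12|z_A-\mu_A(p)|^2$ to $q$. The result is positive definite. It has the form
\eqref{coupled}, because $Z_A\subset\a$ and $A\subset\z(\l_B)$. It agrees with $q$ on $\Sigma$, which is the
annihilator of $A^-$. So $M$ is locally the central quotient of the resulting manifold by $A^-$. \qed

\end{document}
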